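\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\RCD}{RCD}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{The sharp asymptotic constants in Gromov's volume growth estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M^n$, $n\ge3$, be complete and noncompact with $\Ric\ge0$ and $\Scal\ge2$. We prove that
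\[
\limsup_{R\to\infty}R^{2-n}\operatorname{vol}B(o,R)\le4\pi\omega_{n-2},
\]
which is the value for $\R^{n-2}\times S^2$. This was known for $n=3$. We also find the sharp constants under positive intermediate curvature and under a deficit in the volume of unit balls. All three bounds come from one theorem: the asymptotic volume ratio is at most the largest volume of a cross-section at infinity. For $n\ge5$ we show that the scalar curvature bound is not rigid and that the upper limit need not be a limit.
\end{abstract}

\maketitle

\section{Introduction}

All manifolds are smooth, connected, complete and without boundary. We write $V(x,R)=\operatorname{vol}B(x,R)$, $\omega_k$ for the volume of the unit ball of $\R^k$, and $|S^N|$ for the volume of the unit $N$-sphere. The quantity
\[
\VV_k(M)=\limsup_{R\to\infty}\frac{V(o,R)}{\omega_kR^k}
\]
does not depend on $o\in M$. The intermediate curvature \cite{BHJ} of the plane spanned by the first $m$ vectors of an orthonormal basis is $\CC_m=\sum_{a\le m}\sum_{b>a}\sec(e_a,e_b)$. Thus $\CC_2$ is the bi-Ricci curvature and $\CC_{n-1}=\Scal/2$.

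\subsection*{Known results}
Let $M^n$ be noncompact with $\Ric\ge0$. Kong and X.~Zhu \cite{KZ} proved two conjectures of Gromov \cite{Gr}:
\begin{align*}
\Scal\ge\sigma>0\quad&\Longrightarrow\quad V(o,R)\le C(n)\sigma^{-1}R^{n-2},\\
\sup_xV(x,1)\le\omega_n-\epsilon\quad&\Longrightarrow\quad V(o,R)\le C(n,\epsilon)R^{n-1}.
\end{align*}
The first was proved independently by Ge \cite{Ge} and Antonelli \cite{An}. Antonelli \cite{An} and Koirala \cite{Koi} showed that $\CC_{k+1}\ge1$ implies $V(o,R)\le C(n,k)R^k$. Qin \cite{Q} obtained $\VV_{n-2}\le C(n)/\sigma$ when $\Scal\ge\sigma$ outside a set of finite volume.

These results do not give the optimal constant, and the problem of finding it is recorded as open in \cite{An,Z}. To our knowledge, sharp constants were known only for linear growth. Wei, Xu and Zhang \cite{WXZ} found the sharp bound on $\VV_1$, with rigidity, for scalar curvature in dimension three. For bi-Ricci curvature, after work of Antonelli and Xu \cite{AX}, sharp linear bounds were proved by Zhou and J.~Zhu \cite{ZZ} for $n\le7$ and by J.~Zhu \cite{Z} for all $n$.

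\subsection*{New results}

\begin{main}\label{A}
Let $M^n$ be noncompact with $\Ric\ge0$.
\begin{enumerate}
\item[(i)] If $n\ge3$ and $\liminf_{x\to\infty}\Scal\ge\sigma>0$, then $\VV_{n-2}(M)\le8\pi/\sigma$.
\item[(ii)] If $1\le k\le n-2$ and $\liminf_{x\to\infty}\min\CC_{k+1}\ge n-k-1$, then $\VV_k(M)\le|S^{n-k}|$.
\item[(iii)] If $n\ge2$, $0<\epsilon<\omega_n$ and $\limsup_{x\to\infty}V(x,1)\le\omega_n-\epsilon$, then $\VV_{n-1}(M)\le L_\epsilon$, where $L_\epsilon\in(0,2)$ is defined by
\[
\omega_{n-1}\int_{-L_\epsilon/2}^{L_\epsilon/2}(1-s^2)^{(n-1)/2}\,ds=\omega_n-\epsilon .
\]
\end{enumerate}
Equality holds, respectively, for $\R^{n-2}\times S^2(\sqrt{2/\sigma})$, for $\R^k\times S^{n-k}$, and for $\R^{n-1}\times(\R/L_\epsilon\mathbb Z)$.
\end{main}

A \emph{limit of $M$} is a pointed Gromov--Hausdorff limit of $(M,g,x_i)$ for some sequence $x_i\in M$, with no rescaling. For $1\le k\le n-1$ consider the condition
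\begin{equation}\tag{$H_k$}\label{H}
\text{no limit of $M$ splits off a factor $\R^{k+1}$,}
\end{equation}
and put
\[
\Theta_k(M)=\sup\{\HH^{n-k}(Y):\ \R^k\times Y\text{ is a limit of }M\},\qquad\sup\emptyset=0 .
\]

\begin{main}\label{B}
Let $M^n$ be noncompact with $\Ric\ge0$, and assume \eqref{H}.
\begin{enumerate}
\item[(a)] $\VV_k(M)$ is finite, and $\VV_k(M)\le\Theta_k(M)$.
\item[(b)] If $\VV_k(M)>0$, then $V(o,\lambda R)/V(o,R)\to\lambda^k$ as $R\to\infty$, for every $\lambda>0$. Moreover, for every $K>0$, uniformly for $d(o,y)\le K\sqrt t$, the heat kernel satisfies
\[
p_t(o,y)=(1+o(1))\,\frac{\omega_k}{(4\pi)^{k/2}V(o,\sqrt t)}\,e^{-d(o,y)^2/4t}\qquad(t\to\infty).
\]
\item[(c)] If $\VV_k(M)=\Theta_k(M)>0$, then $\R^k$ is a tangent cone of $M$ at infinity.
\end{enumerate}
\end{main}

The next theorem controls the cross-sections $Y$. For $\Ric\ge0$ it also gives the optimal constant in the diameter bound of \cite[\S4]{An}, which was left open there.

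\begin{main}\label{C}
Let $1\le k\le n-2$ and $N=n-k$. Let $X$ be a pointed measured limit of $n$-manifolds $(M_i,x_i)$ with $\Ric\ge0$ and normalized volumes. Suppose that $\CC_{k+1}\ge N-1-o(1)$ on $B(x_i,R)$ for each fixed $R$. Then $X$ does not split off $\R^{k+1}$. If $X=\R^k\times Y$, then $Y$ is a point or an $\RCD(N-1,N)$ space, $\operatorname{diam}Y\le\pi$, and $\HH^N(Y)\le|S^N|$.
\end{main}

In contrast with dimension three, there is no rigidity when $n\ge5$.

\begin{main}\label{D}
For every $n\ge5$ there are two complete metrics on $\R^{n-2}\times S^2$ with $\Ric>0$, $\Scal>2$ and $\VV_{n-2}=4\pi$. For the first, $V(o,R)/(\omega_{n-2}R^{n-2})$ converges to $4\pi$. For the second, its lower limit is $0$.
\end{main}

Our bounds are asymptotic. In Theorem~\ref{A}(iii) this is unavoidable: $\R^{n-2}\times S^2(\rho)$ has a unit-ball deficit, while $V(o,\rho)/\rho^{n-1}\to\infty$ as $\rho\to\infty$. We do not decide whether the constants in (i) and (ii) hold at every finite radius when the growth exponent is at least two, nor whether (i) is rigid for $n=4$.

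\subsection*{Method and credit}
We use the Fisher tensor of the heat kernel, its evolution equation and its relation to the Nash entropy, as in Ge \cite{Ge}; see also \cite{Koi}. Its monotonicity in the scale appears, for Ricci flow, in Chow--Koirala \cite{ChK}. That eigenvalues close to $1$ produce splitting functions is an idea of \cite{KZ,ChK}.

Section~\ref{s:entropy} gives a sharp bound on the entropy. In general the entropy determines the volume only up to a dimensional factor, and removing this factor is the main difficulty. For this we introduce a stress tensor for the entropy (Section~\ref{s:stress}). It yields a $k$-dimensional almost monotonicity formula for the Perelman--Ni $\mathcal W$-entropy \cite{Ni}, corrected by twice the entropy of the cross-sections (Section~\ref{s:mono}).

The integration by parts in Section~\ref{s:cross} sharpens the Weitzenb\"ock arguments of \cite{KZ,An}. The slowly oscillating metric in Section~\ref{s:ex} is in the spirit of Colding--Naber \cite{CoN}.

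\section{Preliminaries}

Until Section~\ref{s:ex} we assume $\Ric\ge0$. Symmetric $2$-tensors are identified with endomorphisms. A dot denotes the inner product, and tensor norms are Hilbert--Schmidt norms. In this section $C$ depends only on $n$ and on indicated parameters.

\subsection{The heat kernel}
Let $P_t=e^{t\Delta}$, with kernel $p_t$. Put
\[
\ell_t=\log p_t,\qquad \varrho_t(x,y)=\bigl(1+d(x,y)^2/t\bigr)^{1/2},\qquad \Gamma_2(w)=|\nabla^2w|^2+\Ric(\nabla w,\nabla w).
\]
By Li--Yau \cite{LY}, for $0<\xi\le1$ and $0<s<t$,
\begin{gather}
C_\xi^{-1}e^{-d(x,y)^2/(4-\xi)t}\le V(x,\sqrt t)\,p_t(x,y)\le C_\xi e^{-d(x,y)^2/(4+\xi)t},\label{gauss}\\
p_s(x,z)\le(t/s)^{n/2}e^{d(x,y)^2/4(t-s)}p_t(y,z).\label{harnack}
\end{gather}
By Kotschwar \cite{Kot}, $|\nabla_y\ell_t|\le C\varrho_t/\sqrt t$. Let $r=\sqrt t/(2\varrho_t(x,y))$. Together with \eqref{harnack}, this gives $p_{t'}(x',y')\le Cp_t(x,y)$ whenever $d(x,x'),d(y,y')\le r$ and $t-r^2\le t'\le t$. The interior estimate $r|\nabla w|+r^2|\partial_tw|\le C\sup|w|$ for solutions of the heat equation on backward cylinders then gives
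\begin{equation}\label{deriv}
|\nabla_x^a\nabla_y^b\partial_t^jp_t|\le C_j(\varrho_t/\sqrt t)^{a+b+2j}p_t,\qquad a,b\in\{0,1\},\ j\ge0 .
\end{equation}
For compactly supported Lipschitz $\eta$, Bochner's formula gives
\begin{equation}\label{cacc}
\int\eta^2\Gamma_2(w)\le C\int\bigl(\eta^2(\Delta w)^2+|\nabla\eta|^2|\nabla w|^2\bigr).
\end{equation}

Call a smooth function $w$ \emph{tame} if $w$, $\nabla w$ and $\Delta w$ grow at most polynomially. Then $P_sw$ is tame, and $\int_{B(o,R)}\Gamma_2(w)$ grows at most polynomially by \eqref{cacc}. These facts, with \eqref{gauss} and \eqref{deriv}, justify the differentiations under the integral and the integrations by parts against heat kernels below: one inserts a distance cutoff and lets its radius tend to infinity.

Given $x\in M$, $\tau>0$ and a tame $w$, write
\[
w_r=P_{\tau-r}w,\qquad e_r(w)=P_r|\nabla w_r|^2(x)\qquad(0\le r\le\tau).
\]
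Each $e_r$ is a quadratic form in $w$. Let $\Var_{\tau,x}$ be the variance for the measure $p_\tau(x,y)\,dy$. The Bakry--\'Emery identities \cite{BGL} are
\begin{equation}\label{BE}
e_r'(w)=2P_r\Gamma_2(w_r)(x)\ge0,\qquad \Var_{\tau,x}w=2\int_0^\tau e_r(w)\,dr\le2\tau P_\tau|\nabla w|^2(x).
\end{equation}
The last (Poincar\'e) inequality extends to the weighted Sobolev space. With Kato's inequality it gives $\Var_{r,x}|\nabla w_r|\le re_r'(w)$. Since $(1-m)^2\le|1-m^2|$ for the mean $m\ge0$ of $|\nabla w_r|$, we obtain
\begin{equation}\label{kato}
P_r\bigl[(|\nabla w_r|-1)^2\bigr](x)\le2re_r'(w)+|1-e_r(w)|.
\end{equation}

\subsection{Limit spaces}
Let $(M_i^n,x_i)$ have $\Ric\ge0$, and put $m_i=\operatorname{vol}/V(x_i,1)$. A subsequence converges to an $\RCD(0,n)$ space $(X,m)$. We use the following standard facts.
\begin{enumerate}
\item[(L1)] Either $V(x_i,1)\to0$ and $\dim_{\HH}X\le n-1$, or the Riemannian volumes converge to $\HH^n$, which is a multiple of $m$ (the noncollapsed case) \cite{Co,CC2}.
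\item[(L2)] If $X=\R^j\times Y$, then $m=\mathcal L^j\otimes m_Y$ and $Y$ is a point or an $\RCD(0,n-j)$ space \cite{Gi}. In the noncollapsed case $\HH^n=\mathcal L^j\otimes\HH^{n-j}$ \cite{DPG}. Such a splitting exists if $X$ carries $j$ harmonic functions with orthonormal gradients \cite{ABS}.
\item[(L3)] Heat kernels converge \cite{AHT}. If $w_i\to w$ locally uniformly, with locally uniformly bounded gradients and Laplacians, then $\Delta w_i\to\Delta w$ weakly in $L^2_{\rm loc}$ and $w_i\to w$ strongly in $W^{1,2}_{\rm loc}$ \cite{AH}. Hence inner products of gradients of two such sequences converge strongly in $L^2_{\rm loc}$.
\item[(L4)] If $X=\R^j\times Y$ and $R>0$, there are harmonic functions $b_i^1,\dots,b_i^j$ on $B(x_i,R)$ that converge to the coordinates of $\R^j$ and satisfy
\[
|\nabla b_i^a|\le1+o(1),\qquad \int_{B(x_i,R)}\bigl(|\nabla b_i^a\cdot\nabla b_i^c-\delta^{ac}|+\Gamma_2(b_i^a)\bigr)\,dm_i\to0 .
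\]
See \cite{CC1,CN}. The bound on $\Gamma_2$ comes from $2\int\chi\,\Gamma_2(b)=\int(|\nabla b|^2-1)\Delta\chi$, for a Cheeger--Colding cutoff $\chi$ on a larger ball.
\end{enumerate}

\subsection{Entropy and the Fisher tensor}
Define
\[
S_\tau(x)=-\int p_\tau\ell_\tau(x,y)\,dy,\qquad
\Lambda_\tau(x)=2\tau\int d_x\ell_\tau\otimes d_x\ell_\tau\;p_\tau(x,y)\,dy,\qquad D_\tau=-\tau\partial_\tau\Lambda_\tau .
\]
Let $\lambda_1(\tau,x)\ge\dots\ge\lambda_n(\tau,x)$ be the eigenvalues of $\Lambda_\tau(x)$. They are invariant under parabolic rescaling. From \eqref{gauss}, \eqref{deriv} and $(\partial_\tau-\Delta_x)(-p\log p)=|\nabla_xp|^2/p$ we get
\begin{equation}\label{ent}
|S_\tau(x)-\log V(x,\sqrt\tau)|+\sqrt\tau|\nabla S_\tau|+\tau|\partial_\tau S_\tau|\le C,\qquad(\partial_\tau-\Delta)S_\tau=\frac{\tr\Lambda_\tau}{2\tau}.
\end{equation}
For $v\in T_xM$, the function $\zeta^v(y)=2\tau\,\partial_v\ell_\tau(x,y)$ is tame by \eqref{deriv}, and $P_\tau\zeta^v(x)=0$.

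\begin{lemma}\label{basic}
We have $0\le\Lambda_\tau\le g$ and $0\le D_\tau\le Cg$. In particular $\lambda_j(\tau,x)$ is nonincreasing in $\tau$. Moreover,
\begin{equation}\label{zeta}
e_0(\zeta^v)=|\Lambda_\tau v|^2,\qquad\frac1\tau\int_0^\tau e_r(\zeta^v)\,dr=\Lambda_\tau(v,v),\qquad(e_\tau-e_{\tau/4})(\zeta^v)\le4D_\tau(v,v).
\end{equation}
For tame $w$ and $Z=\nabla P_\tau w(x)$,
\begin{gather}
|\partial_vP_\tau w(x)|^2\le\Lambda_\tau(v,v)\frac{\Var_{\tau,x}w}{2\tau}\le\Lambda_\tau(v,v)\,P_\tau|\nabla w|^2(x),\label{CR}\\
(g-\Lambda_\tau)(Z,Z)\le P_\tau|\nabla w|^2(x)-|Z|^2.\label{defect}
\end{gather}
The first inequality in \eqref{CR} holds for all $w$ of polynomial growth.
\end{lemma}

\begin{proof}
By definition $\nabla P_\tau\zeta^v(x)=\Lambda_\tau v$ and $\Var_{\tau,x}\zeta^v=2\tau\Lambda_\tau(v,v)$. With \eqref{BE} this gives the two identities in \eqref{zeta}. Since $e_r$ is nondecreasing, $\Lambda_\tau^2\le\Lambda_\tau$.

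Both $p$ and $q=\partial_vp$ solve the heat equation in $y$, so $(\partial_\tau-\Delta_y)(q^2/p)=-2p|\nabla_y(q/p)|^2$. Integrating in $y$,
\[
D_\tau(v,v)=e_\tau(\zeta^v)-\Lambda_\tau(v,v)=\frac1\tau\int_0^\tau(e_\tau-e_r)(\zeta^v)\,dr .
\]
This gives $D_\tau\ge0$, the inequality in \eqref{zeta}, and, by \eqref{deriv}, $D_\tau\le Cg$.

Inequality \eqref{CR} is Cauchy--Schwarz followed by \eqref{BE}. Taking $v=Z$ in it gives $2|Z|^2\le\Lambda_\tau(Z,Z)+P_\tau|\nabla w|^2(x)$, which is \eqref{defect}.
\end{proof}

\begin{lemma}\label{key}
Let $W$ be a $j$-dimensional space of tame functions, $j\le n$, and let $\eta\ge0$. Suppose that on $W$ the form $e_\tau$ is positive definite and $e_{\tau/4}\ge(1-\eta)e_\tau$. Then
\[
P_{\tau/4}\bigl[1-\lambda_j(\tau/2,\cdot)\bigr](x)\le C\eta .
\]
Consequently, for all $j$, $\tau$ and $x$,
\begin{equation}\label{logistic}
\lambda_j(\tau,x)\,P_{\tau/4}\bigl[1-\lambda_j(\tau/2,\cdot)\bigr](x)\le C\tr D_\tau(x).
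\end{equation}
\end{lemma}

\begin{proof}
Give $W$ the inner product $e_\tau$, and let $w^1,\dots,w^j$ be an orthonormal basis. Choose $s\in[\tau/4,\tau/2]$ with $\tr e_s'\le4j\eta/\tau$, and let $d\nu=p_s(x,y)\,dy$. Consider the quadratic forms
\[
a_y(w)=|\nabla w_s(y)|^2\le b_y(w)=P_{\tau-s}|\nabla w|^2(y).
\]
By \eqref{kato}, $\int(\sqrt{a_y(w)}-1)^2d\nu\le C\eta$ for every unit $w\in W$. Apply Chebyshev's inequality to the finitely many vectors $w^a$ and $(w^a+w^c)/\sqrt2$, $a\ne c$, and polarize. This shows that $a_y\ge\frac12e_\tau$ for all $y$ outside a set of $\nu$-measure at most $C\eta$.

For such $y$, the vectors $\nabla w_s(y)$ fill a $j$-dimensional subspace. By \eqref{defect} and the min-max principle,
\[
1-\lambda_j(\tau-s,y)\le2\tr(b_y-a_y).
\]
Also $\int\tr(b_y-a_y)\,d\nu=\tr(e_\tau-e_s)\le j\eta$. Hence $P_s[1-\lambda_j(\tau-s,\cdot)](x)\le C\eta$. The first claim follows because $\lambda_j(\tau/2,\cdot)\ge\lambda_j(\tau-s,\cdot)$ and $p_{\tau/4}\le2^{n/2}p_s$.

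For \eqref{logistic} we may assume $\lambda_j(\tau,x)>0$. Take $W=\{\zeta^v\}$, with $v$ in the span of the first $j$ eigenvectors of $\Lambda_\tau(x)$. By \eqref{zeta} the hypothesis holds with $\eta=4\tr D_\tau(x)/\lambda_j(\tau,x)$.
\end{proof}

\begin{lemma}\label{split}
If $(M_i^n,x_i)$ have $\Ric\ge0$ and $\lambda_j(1,x_i)\to1$, then every limit of $(M_i,x_i)$ splits off $\R^j$.
\end{lemma}

\begin{proof}
Take $\tau=1$ and $\zeta^a=\zeta^{v_a}$, where $v_1,\dots,v_j$ are the first $j$ orthonormal eigenvectors of $\Lambda_1(x_i)$. Regard $e_r$ as a form on $\R^j$. By \eqref{zeta} and monotonicity, $e_r\to I$ uniformly for $r\le3/4$. Choose $s\in[\frac18,\frac14]$ and $s'\in[\frac12,\frac34]$, depending on $i$, with $\tr e_s'+\tr e_{s'}'\to0$. Put $b_i^a=\zeta_s^a-\zeta_s^a(x_i)$. By \eqref{harnack}, on $B(x_i,R)$,
\[
|\nabla b_i^a|^2\le P_{s'-s}|\nabla\zeta^a_{s'}|^2\le C_R,\qquad(\Delta b_i^a)^2\le P_{s'-s}(\Delta\zeta^a_{s'})^2\le C_R\tr e'_{s'}\to0 .
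\]
By \eqref{kato}, \eqref{gauss} and polarization, $\nabla b_i^a\cdot\nabla b_i^c\to\delta^{ac}$ in $L^1(B(x_i,R),m_i)$. By (L3), a subsequence of the $b_i^a$ converges to harmonic functions with orthonormal gradients. Now apply (L2).
\end{proof}

\section{The sharp entropy bound}\label{s:entropy}

In this section $M$ satisfies \eqref{H}, and constants may depend on $M$.

\begin{lemma}\label{decay}
There are $C,\alpha>0$ such that $\lambda_{k+1}(\tau,x)\le C\tau^{-2\alpha}$ for all $\tau>0$ and $x\in M$.
\end{lemma}

\begin{proof}
Put $j=k+1$. By Lemma~\ref{split} and \eqref{H}, $\sup_x\lambda_j(1,x)<1$. Fix $\tau\ge4$ and $x$ with $\lambda_j(\tau,x)>0$. Regard $e_r(\zeta^v)$ as a positive definite form in $v$ on the span of the first $j$ eigenvectors of $\Lambda_\tau(x)$.

For $2\le r\le\tau$, apply Lemma~\ref{key} with terminal time $r$ to the functions $\zeta_r^v$. Since $\lambda_j(r/2,\cdot)\le\lambda_j(1,\cdot)$, the least eigenvalue of $e_{r/4}$ relative to $e_r$ is at most $1-c$, for a fixed $c>0$. The other eigenvalues are at most $1$, so $\det e_{r/4}\le(1-c)\det e_r$.

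Iterating from $r=\tau/2$ gives $\det e_0\le C\tau^{-c'}\det e_{\tau/2}$, with $c'>0$. By \eqref{zeta}, $e_0=\Lambda_\tau^2$ and $e_{\tau/2}\le2\Lambda_\tau$. Hence $\lambda_j^j\le\lambda_1\cdots\lambda_j\le C\tau^{-c'}$.
\end{proof}

Put
\[
u_t(x)=S_t(x)-\tfrac k2\log(4\pi et).
\]
On a product $\R^k\times Y$ this is the entropy of the heat kernel of $Y$. By Lemma~\ref{decay}, $k-\tr\Lambda_s\ge1-\lambda_k(s,\cdot)-Cs^{-2\alpha}$. So \eqref{ent} and Duhamel's formula give, for $1\le\tau\le t$,
\begin{equation}\label{duhamel}
u_t(x)+\int_\tau^tP_{t-s}\bigl[1-\lambda_k(s,\cdot)\bigr](x)\,\frac{ds}{2s}\le P_{t-\tau}u_\tau(x)+C\tau^{-2\alpha}.
\end{equation}
Since $V(x,1)\le\omega_n$, we have $u_1\le C$. Taking $\tau=1$ gives
\begin{equation}\label{ubound}
u_t(x)\le C\qquad(t\ge1,\ x\in M).
\end{equation}

\begin{proposition}\label{sharpent}
Suppose that $t_i\to\infty$ and that $u_{t_i}(o)$ is bounded below. Then
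\[
\limsup_{i\to\infty}\bigl(u_{t_i}(o)+J_i\bigr)\le\log\Theta_k(M),\qquad J_i:=\int_{t_i/2}^{t_i}P_{t_i-s}\bigl[1-\lambda_k(s,\cdot)\bigr](o)\,\frac{ds}{2s}\ge0 .
\]
\end{proposition}

\begin{proof}
Fix $\tau\ge1$ and $\theta>\Theta_k(M)$. We claim that there is $\gamma>0$ such that
\begin{equation}\label{good}
\lambda_k(1,x)\ge1-\gamma\quad\Longrightarrow\quad u_\tau(x)\le\log\theta .
\end{equation}
Otherwise there are $x_i$ with $\lambda_k(1,x_i)\to1$ and $u_\tau(x_i)>\log\theta$. By \eqref{ent} the sequence $(M,x_i)$ is noncollapsed. By Lemma~\ref{split}, (L1) and (L2), a subsequence converges to $(\R^k\times Y,\mathcal L^k\otimes\HH^{n-k})$. By (L3) and \eqref{gauss}, $u_\tau(x_i)$ converges to the entropy of a heat kernel measure of $(Y,\HH^{n-k})$. By Jensen's inequality this is at most $\log\HH^{n-k}(Y)<\log\theta$, a contradiction.

Next use \eqref{duhamel} with lower limit $1$. For $1\le s\le t_i/2$ we have $\lambda_k(s,\cdot)\le\lambda_k(1,\cdot)$ and $p_{t_i/2}\le2^{n/2}p_{t_i-s}$. Therefore
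\[
P_{t_i/2}[1-\lambda_k(1,\cdot)](o)\le C/\log(t_i/2)\to0 .
\]
By \eqref{gauss}, $p_{t_i-\tau}(o,\cdot)\le C_Kp_{t_i/2}(o,\cdot)$ on $B(o,K\sqrt{t_i})$ for large $i$, and the mass of $p_{t_i-\tau}(o,\cdot)$ outside this ball is uniformly small for large $K$. So $P_{t_i-\tau}[1-\lambda_k(1,\cdot)](o)\to0$.

With \eqref{good} and \eqref{ubound} this yields $\limsup_iP_{t_i-\tau}u_\tau(o)\le\log\theta$. Insert this in \eqref{duhamel}, and let $\tau\to\infty$ and $\theta\downarrow\Theta_k(M)$.
\end{proof}

\section{A stress tensor for the entropy}\label{s:stress}

This section uses only $\Ric\ge0$, and its constants depend only on $n$. Fix $o\in M$ and write
\[
\mu=\mu_t=p_t(o,\cdot),\qquad\phi=-\log\mu,\qquad A=2t\nabla^2\phi,\qquad\E F=\int F\mu .
\]
Let $0<\tau\le c_0t$, where $c_0=c_0(n)$ is small, and put $\eps=\sqrt{\tau/t}$.

We first record how to move the weight $\mu$. Let $0<s\le\tau$. Integrating \eqref{deriv} along a geodesic gives
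\[
|\phi(x)-\phi(z)|\le C\eps\bigl(\varrho_s(x,z)^2+\varrho_t(o,z)^2\bigr).
\]
Put $\Omega=\exp(\varrho_t(o,\cdot)^2/100)$. For $c_0$ small, convexity of the exponential gives $|\mu(x)-\mu(z)|\le C\eps\,e^{\varrho_s(x,z)^2/100}\Omega(z)\mu(z)$. By \eqref{gauss},
\begin{equation}\label{weight}
\int|\mu(x)-\mu(z)|\,\varrho_s(x,z)^4p_s(x,z)\,dx\le C\eps\,\Omega(z)\mu(z),\qquad\E\Omega^4\le C .
\end{equation}
We have $\Delta\phi=\partial_t\phi+|\nabla\phi|^2$. So \eqref{deriv}, together with \eqref{cacc} for $\eta^2$ increasing to $\mu$, gives
\begin{equation}\label{phi}
\E\,\Gamma_2(\phi)\le Ct^{-2},\qquad\E\bigl[\Omega|\nabla\Delta\phi|\bigr]\le Ct^{-3/2}.
\end{equation}
By \eqref{ent}, $|\E[\tau\Delta S_\tau]|\le\tau\int|\nabla\mu||\nabla S_\tau|\le C\eps$, and therefore
\begin{equation}\label{dtau}
\E[2\tau\partial_\tau S_\tau]=\E\tr\Lambda_\tau+O(\eps).
\end{equation}

Let $f^x=\ell_\tau(x,\cdot)$ and $f_s^x=P_{\tau-s}f^x$. For $v,w\in T_zM$ and $0<s<\tau$ define
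\begin{align*}
T^s(v,w)&=2\int\partial_vp_s(z,x)\,\partial_wf_s^x(z)\,dx\\
&=2\iint\partial_vp_s(z,x)\,\partial_wp_{\tau-s}(z,y)\,\ell_\tau(x,y)\,dx\,dy,
\end{align*}
and set $T=\int_0^\tau T^s\,ds$. Since $T^s(v,w)=T^{\tau-s}(w,v)$, the tensor $T$ is symmetric and
\begin{equation}\label{half}
T(v,w)=\int_0^{\tau/2}\bigl(T^s(v,w)+T^s(w,v)\bigr)\,ds .
\end{equation}
By \eqref{CR} and \eqref{deriv},
\begin{equation}\label{df}
|\partial_wf_s^x(z)|\le C\tau^{-1/2}\varrho_\tau(x,z)\,\Lambda_{\tau-s}(w,w)^{1/2}.
\end{equation}
For unit $v,w$, the first integrand in the definition of $T^s$ is thus bounded by $C(s\tau)^{-1/2}\varrho_s^2p_s$. Note that $\int_0^\tau(s\tau)^{-1/2}ds=2$.

\begin{proposition}\label{stress}
Put $\kappa=\E\tr(D_\tau+\Lambda_{\tau/2}-\Lambda_\tau)\ge0$. Then
\begin{enumerate}
\item[(a)] $|T(v,v)|\le C|v|\,\Lambda_{\tau/2}(v,v)^{1/2}$;
\item[(b)] $2t\,\partial_t(\E S_\tau)=\E[\tr A-A\cdot T]+O(\eps)$;
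\item[(c)] $\E\tr T=\E\tr\Lambda_\tau+O(\eps)$;
\item[(d)] $\E|T-\Lambda_\tau|^2\le C(\kappa+\eps)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) This follows from \eqref{half}, \eqref{df} and $\Lambda_{\tau-s}\le\Lambda_{\tau/2}$ for $s\le\tau/2$.

\smallskip
(b) Fix $x$ and let $G_s=\nabla\phi\cdot\nabla f_s^x$. The polarized Bochner formula reads
\[
(\partial_s+\Delta)G_s=2\operatorname{div}(\nabla^2\phi\,\nabla f_s^x)-\nabla\Delta\phi\cdot\nabla f_s^x .
\]
Since $\nabla S_\tau(x)=-(\nabla f_0^x)(x)$, we have $G_0(x)=-\nabla\phi\cdot\nabla S_\tau(x)$. Integration by parts gives $P_\tau G_\tau(x)=-P_\tau\Delta\phi(x)$. Integrating $\frac d{ds}P_sG_s(x)$ over $(0,\tau)$, we obtain
\[
\nabla\phi\cdot\nabla S_\tau(x)=P_\tau\Delta\phi(x)-\int_0^\tau\!\!\int\Bigl[2\nabla^2\phi\bigl(\nabla p_s(x,\cdot),\nabla f_s^x\bigr)+p_s(x,\cdot)\nabla\Delta\phi\cdot\nabla f_s^x\Bigr](z)\,dz\,ds .
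\]
Integrate this against $\mu(x)\,dx$. The left side becomes $\int S_\tau\Delta\mu=\partial_t(\E S_\tau)$. In the first two terms on the right, replace $\mu(x)$ by $\mu(z)$. By \eqref{weight} and \eqref{phi} the error is $O(\eps/t)$, and the result is $\E[\Delta\phi-\nabla^2\phi\cdot T]$. By \eqref{df}, \eqref{weight} and \eqref{phi}, the last term is bounded by $C\sqrt\tau\,\E[\Omega|\nabla\Delta\phi|]\le C\eps/t$.

\smallskip
(c) For fixed $x$ and $s$,
\[
2\int\nabla p_s(x,\cdot)\cdot\nabla f_s^x=-2P_\tau\Delta f^x(x)=2\partial_\tau S_\tau(x).
\]
Integrate against $\mu(x)\,dx\,ds$, replace $\mu(x)$ by $\mu(z)$ on the left using \eqref{weight}, and apply \eqref{dtau}.

\smallskip
(d) \emph{Step 1: we show that}
\begin{equation}\label{proj}
\E\tr(\Lambda_\tau-\Lambda_\tau^2)\le C(\kappa+\eps).
\end{equation}
Let $P=P_{\tau/8}$. By \eqref{weight}, $\E[F_1\,PF_2]=\E[PF_1\,F_2]+O(\eps)$ whenever $|F_1|,|F_2|\le1$. Put $a=\lambda_j(\tau,\cdot)$ and $a'=\lambda_j(\tau/2,\cdot)\ge a$. Jensen's inequality gives $P[a(1-a)]\le Pa\,P(1-a)$. Hence
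\begin{align*}
\E[a(1-a)]&\le\E[Pa\,P(1-a)]+C\eps\le\E[a\,P^2(1-a)]+C\eps\\
&\le\E[a\,P^2(1-a')]+\E[a'-a]+C\eps .
\end{align*}
Apply \eqref{logistic} and sum over $j$ to get \eqref{proj}.

\smallskip
\emph{Step 2.} Let $Q(x,y)=2\tau\Delta_x\ell_\tau(x,y)+\tr\Lambda_\tau(x)$, so that $|Q|\le C\varrho_\tau^2$. We show that
\begin{equation}\label{Q}
\iint Q^2\,p_\tau(x,y)\,\mu(x)\,dx\,dy\le C(\kappa+\eps).
\end{equation}
Integrate the identity $(\partial_\tau-\Delta_x)(p_\tau|\nabla_x\ell_\tau|^2)=-2p_\tau\Gamma_2(\ell_\tau(\cdot,y))$ against $\mu(x)\,dx\,dy$. Since $\int|\Delta\mu|\le C/t$, this gives
\[
\iint|2\tau\nabla_x^2\ell_\tau|^2p_\tau\,\mu\le\E\tr(\Lambda_\tau+D_\tau)+C\eps^2 .
\]
Differentiating $\int p_\tau\,dy=1$ twice in $x$, which local parabolic regularity permits, gives $\int2\tau\nabla_x^2\ell_\tau\,p_\tau\,dy=-\Lambda_\tau$. Therefore
\[
\iint|2\tau\nabla_x^2\ell_\tau+\Lambda_\tau|^2p_\tau\,\mu\le\E\tr(\Lambda_\tau-\Lambda_\tau^2+D_\tau)+C\eps^2 .
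\]
Since $Q=\tr(2\tau\nabla_x^2\ell_\tau+\Lambda_\tau)$, \eqref{Q} follows from \eqref{proj}.

\smallskip
\emph{Step 3.} By \eqref{half} it suffices to prove $\E|\tau T^s-\Lambda_\tau|^2\le C(\kappa+\eps)$ for $s\le\tau/2$. Let $v,w\in T_zM$ be unit vectors, and form $\zeta^v$ and $e_r$ with base point $z$. In the definition of $T^s$ write
\[
P_s[\ell_\tau(\cdot,y)]=\ell_\tau(\cdot,y)+\int_0^sP_\sigma[\Delta_x\ell_\tau(\cdot,y)]\,d\sigma .
\]
Since $\int\partial_wp_{\tau-s}(z,y)\,dy=0$ and $\partial_w\zeta_0^v(z)=\Lambda_\tau(v,w)$, we obtain
\begin{equation}\label{two}
(\tau T^s-\Lambda_\tau)(v,w)=\partial_w(\zeta_s^v-\zeta_0^v)(z)+\int_0^s\!\!\iint\partial_vp_\sigma(z,x)\,\partial_wp_{\tau-s}(z,y)\,Q(x,y)\,dx\,dy\,d\sigma .
\end{equation}

For the first term, let $\sigma\le\tau/2$ and $3\tau/4\le r<\tau$. Then $\partial_\sigma\zeta_\sigma^v=-P_{r-\sigma}\Delta\zeta_r^v$. By \eqref{CR}, \eqref{harnack} and \eqref{BE},
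\[
|\nabla\partial_\sigma\zeta_\sigma^v|^2(z)\le\frac C\tau P_{r-\sigma}(\Delta\zeta_r^v)^2(z)\le\frac C\tau P_r\Gamma_2(\zeta_r^v)(z)\le\frac C\tau e_r'(\zeta^v).
\]
Average over $r$, use \eqref{zeta}, and integrate in $\sigma$. This gives $|\nabla(\zeta_s^v-\zeta_0^v)(z)|^2\le C\tr D_\tau(z)$, whose $\E$-average is at most $C\kappa$.

For the second term, use Cauchy--Schwarz, $\Lambda\le g$, and $p_{\tau-s}\le2^{n/2}p_{\tau-\sigma}$. Its absolute value is at most
\[
C\int_0^s(\sigma\tau)^{-1/2}I_\sigma(z)^{1/2}\,d\sigma,\qquad I_\sigma(z)=\iint p_\sigma(z,x)\,p_{\tau-\sigma}(z,y)\,Q(x,y)^2\,dx\,dy .
\]
Now $\int p_{\tau-\sigma}(z,y)Q(x,y)^2dy\le C\varrho_\sigma(x,z)^4$. So by \eqref{weight} we may replace $\mu(z)$ by $\mu(x)$ in $\E I_\sigma$, with error $O(\eps)$. Integration in $z$ then gives the left side of \eqref{Q}. Thus $\E I_\sigma\le C(\kappa+\eps)$, and Minkowski's inequality completes the proof.
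\end{proof}

\section{Almost monotonicity and the proof of Theorem \ref{B}}\label{s:mono}

Assume \eqref{H} again, and allow constants to depend on $M$. Write $S(t)=S_t(o)$, $u(t)=u_t(o)$, and
\[
\mathcal W(t)=tS'(t)+u(t),\qquad h(t,\tau)=\E u_\tau,\qquad\delta(t,\tau)=\E[k-\tr\Lambda_\tau],
\]
where $\E$ is taken at time $t$. For $1\le\tau\le c_0t$, Lemma~\ref{decay}, \eqref{ubound} and \eqref{dtau} give
\begin{equation}\label{hd}
\begin{gathered}
-C\tau^{-\alpha}\le\delta\le k,\qquad h\le C,\qquad2\tau\partial_\tau h=-\delta+O(\eps),\\
\kappa=\tau\partial_\tau\delta+\delta(t,\tau)-\delta(t,\tau/2)\le C .
\end{gathered}
\end{equation}

\begin{lemma}\label{fixed}
There is $C_1=C_1(n)$ such that, for $1\le\tau\le c_0t$,
\[
t\mathcal W'-2t\,\partial_th\le-\tfrac14\E|A-\Lambda_\tau|^2-\tfrac14\delta+C_1\kappa+C(\eps+\tau^{-\alpha}).
\]
\end{lemma}

\begin{proof}
Recall that $S'=\E|\nabla\phi|^2=\E\Delta\phi$ and $S''=-2\E\,\Gamma_2(\phi)$ \cite{Ni}. Hence
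\[
t\mathcal W'=t^2S''+2tS'-\tfrac k2\le-\tfrac12\E|A|^2+\E\tr A-\tfrac k2 .
\]
Subtract Proposition~\ref{stress}(b) and complete the square:
\begin{equation}\label{square}
t\mathcal W'-2t\,\partial_th\le-\tfrac12\E|A-T|^2+\tfrac12\bigl(\E|T|^2-k\bigr)+C\eps .
\end{equation}

At a given point, let $\Pi$ be the projection onto the span of the first $k$ eigenvectors of $\Lambda_{\tau/2}$. By Lemma~\ref{decay}, Proposition~\ref{stress}(a) and $\Lambda_\tau\le\Lambda_{\tau/2}$,
\[
T\cdot\Pi=\tr T+O(\tau^{-\alpha}),\qquad\Lambda_\tau\cdot\Pi=\tr\Lambda_\tau+O(\tau^{-\alpha}).
\]
Since $|\Lambda_\tau|^2\le\tr\Lambda_\tau$, we get $|\Lambda_\tau-\Pi|^2\le k-\tr\Lambda_\tau+C\tau^{-\alpha}$. Therefore
\[
|T|^2=|T-\Pi|^2+2\,T\cdot\Pi-k\le\tfrac32(k-\tr\Lambda_\tau)+3|T-\Lambda_\tau|^2+2\tr T-k+C\tau^{-\alpha}.
\]
Proposition~\ref{stress}(c) and (d) now give
\[
\E|T|^2\le k-\tfrac12\delta+C(n)\kappa+C(\eps+\tau^{-\alpha}).
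\]
Insert this in \eqref{square}. Then use $|A-T|^2\ge\frac12|A-\Lambda_\tau|^2-|T-\Lambda_\tau|^2$ and Proposition~\ref{stress}(d) again.
\end{proof}

The error $\kappa$ measures how fast $\delta$ changes with $\log\tau$. We absorb it by averaging over $\tau$ with a slowly decaying weight. Fix $a>0$ with $2aC_1\le1/16$. For large $t$ put
\[
\tau(t,\theta)=\min(t^{1/8}e^\theta,\,t^{1/2}),\qquad\overline F(t)=\int_0^\infty F\bigl(t,\tau(t,\theta)\bigr)\,ae^{-a\theta}\,d\theta .
\]

\begin{proposition}\label{mono}
There is $c\in(0,\frac14]$ such that, for all large $t$,
\[
t\frac d{dt}\bigl(\mathcal W-2\overline h\bigr)\le-\tfrac14\,\overline{\E|A-\Lambda_\tau|^2}-\tfrac1{16}\,\overline{|\delta|}+Ct^{-c}.
\]
\end{proposition}

\begin{proof}
Let $\theta_*=\frac38\log t$ and $c=\min(\frac14,\frac\alpha8,\frac{3a}8)$. Then $\eps+\tau^{-\alpha}\le2t^{-c}$ for all $\theta$, and the range $\theta\ge\theta_*$ has weight at most $t^{-c}$. For $\theta<\theta_*$ we have $\tau\partial_\tau=\partial_\theta$. Integration by parts and the shift $\theta\mapsto\theta-\log2$, with the bounds in \eqref{hd}, give
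\[
\overline{\tau\partial_\tau\delta}\le a\,\overline\delta+Ct^{-c},\qquad\overline{\delta(t,\tau/2)}\ge2^{-a}\,\overline\delta-Ct^{-c}.
\]
Hence $\overline\kappa\le2a\,\overline\delta+Ct^{-c}$.

For $\theta<\theta_*$ we also have $t\partial_t\tau=\tau/8$. So \eqref{hd} gives
\[
2t\frac{d\overline h}{dt}=\overline{2t\,\partial_th}-\tfrac18\overline\delta+O(t^{-c}).
\]
Average Lemma~\ref{fixed}. The resulting coefficient of $\overline\delta$ is $-\frac14+\frac18+2aC_1\le-\frac1{16}$. Finally, $\overline{|\delta|}\le\overline\delta+Ct^{-c}$.
\end{proof}

\begin{proposition}\label{asym}
Suppose that $\limsup_{t\to\infty}u(t)>-\infty$. Then $tu'(t)\to0$, and for every $K$,
\begin{equation}\label{hk}
p_t(o,y)=(1+o(1))\,e^{-u(t)}(4\pi t)^{-k/2}e^{-d(o,y)^2/4t}\quad\text{uniformly for }d(o,y)\le K\sqrt t .
\end{equation}
Moreover $V(o,R)=(1+o(1))\,\omega_kR^ke^{u(R^2)}$.
\end{proposition}

\begin{proof}
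Since $S'\ge0$ and $\overline h\le C$, the function $\mathcal W-2\overline h\ge u-C$ is bounded below along a sequence tending to infinity. By Proposition~\ref{mono},
\begin{equation}\label{R}
\int^\infty\mathcal R(t)\,\frac{dt}t<\infty,\qquad\mathcal R:=\overline{\E|A-\Lambda_\tau|^2}+\overline{|\delta|}+t^{-c}.
\end{equation}

\emph{Step 1.} By Lemma~\ref{decay}, $\E(k-\tr\Lambda_\tau)^2\le C(|\delta|+\tau^{-\alpha})$. Hence
\begin{equation}\label{trA}
\E(\tr A-k)^2\le C\mathcal R .
\end{equation}
Since $2tu'=\E\tr A-k$, the function $tu'$ is square integrable in $\log t$. It is Lipschitz in $\log t$ by \eqref{phi}. Therefore $tu'\to0$.

\smallskip
\emph{Step 2.} Let $q=t\partial_t\phi+\phi-S(t)$. We claim that $q\to0$ uniformly on $B=B(o,K\sqrt t)$, for every $K\ge1$. Write
\[
q=\tfrac12\tr A+G-S(t),\qquad G=\phi-t|\nabla\phi|^2,\qquad\nabla G=(g-A)\nabla\phi .
\]
Apply \eqref{defect} to $w=\mu_{t-\tau}$ and integrate over $M$:
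\[
\int(g-\Lambda_\tau)(\nabla\mu_t,\nabla\mu_t)\le\int|\nabla\mu_{t-\tau}|^2-\int|\nabla\mu_t|^2=2\int_{t-\tau}^t\!\int(\partial_s\mu_s)^2\le\frac{C\tau}{t^2V(o,\sqrt t)} .
\]
On $B$, the function $\mu_t$ is comparable to $1/\operatorname{vol}B$, and $t|\nabla\phi|^2\le C_K$. Writing $g-A=(g-\Lambda_\tau)+(\Lambda_\tau-A)$ and averaging over $\theta$, we find that the mean of $t|\nabla G|^2$ over $B$ is at most $C_K\mathcal R$. The Poincar\'e inequality on $B$ and \eqref{trA} give
\begin{equation}\label{osc}
\frac1{\operatorname{vol}B}\int_B|q-q_B|^2\le C_K\mathcal R(t),
\end{equation}
where $q_B$ is the mean of $q$ over $B$.

By \eqref{gauss}, \eqref{deriv} and \eqref{ent},
\begin{equation}\label{qlip}
|q|+\sqrt t\,|\nabla q|+t|\partial_tq|\le C\varrho_t(o,\cdot)^4 .
\end{equation}
Suppose that the oscillation of $q(t_i,\cdot)$ on $B(o,K\sqrt{t_i})$ stays above a positive number for some $t_i\to\infty$. By \eqref{qlip} and Bishop--Gromov, the left side of \eqref{osc}, with $2K$ in place of $K$, is then bounded below by a positive constant on intervals $[t_i,(1+c')t_i]$, with $c'>0$ fixed. This contradicts \eqref{R}. So the oscillation tends to zero for every $K$.

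Finally $\E q=0$. By \eqref{qlip}, the part of this integral outside $B$ is small for large $K$, uniformly in $t$. This proves the claim.

\smallskip
\emph{Step 3.} Let $\psi=\phi-S(t)+k/2$. Then $\partial_t(t\psi)=q-tu'$. Fix $K$ and $\eta\in(0,1)$, and integrate over $[\eta t,t]$. By Steps 1 and 2,
\[
\psi(t,y)=\eta\,\psi(\eta t,y)+o(1)\quad\text{uniformly for }d:=d(o,y)\le K\sqrt t .
\]
By \eqref{gauss} and \eqref{ent},
\[
\frac{d^2}{(4+\xi)t}-C_\xi\eta\le\eta\,\psi(\eta t,y)\le\frac{d^2}{(4-\xi)t}+C_\xi\eta .
\]
Let $t\to\infty$, then $\eta\to0$, then $\xi\to0$. We get $\psi=d^2/4t+o(1)$. Since $S(t)-k/2=u(t)+\frac k2\log(4\pi t)$, this is \eqref{hk}.

\smallskip
\emph{Step 4.} Integrate \eqref{hk}. The tails are uniformly small by \eqref{gauss}, \eqref{ent} and Bishop--Gromov. Hence
\[
\int_0^\infty e^{-s/4t}\,dU(s)\sim(4\pi t)^{k/2}e^{u(t)},\qquad U(s)=V(o,\sqrt s).
\]
The function $e^u$ is slowly varying by Step 1. Karamata's Tauberian theorem \cite[XIII.5]{Fe} gives $U(s)\sim(\pi s)^{k/2}e^{u(s)}/\Gamma(\frac k2+1)=\omega_ks^{k/2}e^{u(s)}$.
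\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By \eqref{ent} and \eqref{ubound}, $\VV_k(M)$ is finite. We may assume that it is positive, so that $\limsup u>-\infty$. Proposition~\ref{asym} gives (b), and also $\VV_k(M)=\exp(\limsup u)$. Now (a) follows from Proposition~\ref{sharpent}.

For (c), choose $t_i\to\infty$ with $u(t_i)\to\log\Theta_k(M)$. Then $J_i\to0$ in Proposition~\ref{sharpent}. Restrict that integral to $s\le3t_i/4$, and use \eqref{gauss} and the monotonicity of $\lambda_k$. This gives points $x_i\in B(o,\sqrt{t_i})$ with $\lambda_k(t_i/2,x_i)\to1$. By Lemma~\ref{split}, a subsequence of $(M,2g/t_i,o)$ converges to a product $(\R^k\times Y,(0,y))$. By (b), the ball of radius $r$ about $(0,y)$ has measure $r^k$, that is,
\[
\omega_k\int_Y\bigl(1-d(y,\cdot)^2/r^2\bigr)_+^{k/2}\,dm_Y=1\qquad\text{for all }r>0 .
\]
This forces $m_Y$ to be concentrated at $y$. Hence $Y$ is a point.
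\end{proof}

\section{Cross-sections: proofs of Theorems \ref{C} and \ref{A}}\label{s:cross}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $X=\R^k\times Y$, and take $b_i^1,\dots,b_i^k$ on a ball $B_i=B(x_i,R)$ as in (L4). Integrals on $M_i$ are taken with respect to $m_i$.

\smallskip
\emph{Step 1: a weak Ricci bound.} Let $F_i$ be smooth on $B_i$, with $\sup|\nabla F_i|$ and $\int_{B_i}\Gamma_2(F_i)$ bounded. Let $\eta_i\ge0$ be uniformly Lipschitz and compactly supported in $B_i$. We claim that
\begin{equation}\label{weakric}
\int\eta_i\Ric(\nabla F_i,\nabla F_i)\ge(N-1)\int\eta_i\Bigl(|\nabla F_i|^2-\sum_{a=1}^k(\nabla F_i\cdot\nabla b_i^a)^2\Bigr)-o(1).
\end{equation}

Put $U_a=\nabla b_i^a$ for $a\le k$, $U_{k+1}=\nabla F_i$, and $H=(U_a\cdot U_b)_{a,b\le k+1}$. For a $(k+1)$-plane $W$ we have $\CC_{k+1}(W)=\tr_W\Ric-\tr_{\wedge^2W}\Rm$, where $\Rm$ is the curvature form on bivectors. Where $\det H>0$, it follows that
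\begin{equation}\label{cof}
(N-1-o(1))\det H\le\sum_{a,b}\gamma^{ab}\Ric(U_a,U_b)-\sum_{a<b,\ c<d}\gamma^{ab,cd}\Rm(U_a\wedge U_b,U_c\wedge U_d).
\end{equation}
Here $(\gamma^{ab})=(\det H)H^{-1}$ and $(\gamma^{ab,cd})=(\det H)\wedge^2(H^{-1})$. By Jacobi's identity for complementary minors, these coefficients are polynomials in $H$. Independent tuples of vectors are dense, so \eqref{cof} also holds where $\det H=0$.

Multiply \eqref{cof} by $\eta_i$ and integrate. In each term of the second sum we have $a\le k$, and the curvature factor equals $\pm(\nabla^2_{U_c,U_d}U_a-\nabla^2_{U_d,U_c}U_a)\cdot U_b$. One integration by parts bounds the integral of this term by
\[
C\int_{B_i}|\nabla U_a|\Bigl(1+\sum_{e=1}^{k+1}|\nabla U_e|\Bigr).
\]
This tends to zero, because $\nabla U_a\to0$ in $L^2$ and every $\nabla U_e$ is bounded in $L^2$.

In the first sum, the terms with $\min(a,b)\le k$ tend to zero in $L^1$, by (L4) and Cauchy--Schwarz for the nonnegative form $\Ric$. The remaining coefficient satisfies $\gamma^{k+1,k+1}\le\prod_{a\le k}|U_a|^2\le1+o(1)$. Finally, $\det H-|\nabla F_i|^2+\sum_a(\nabla F_i\cdot\nabla b_i^a)^2\to0$ in $L^1$. This proves \eqref{weakric}.

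\smallskip
\emph{Step 2: compactness of $Y$.} If $X$ splits off $\R^{k+1}$, take $F_i=b_i^{k+1}$ and a distance cutoff in \eqref{weakric}. The left side tends to $0$, while the right side stays bounded below by a positive constant. This contradiction proves the first assertion.

If $Y$ were noncompact, we could move the base point to infinity along a ray of $Y$. The resulting limit splits off $\R^{k+1}$. By a diagonal argument it again satisfies the hypotheses of the theorem, which is impossible. So $Y$ is compact. We may assume that it is not a point.

\smallskip
\emph{Step 3: Bochner's inequality on $Y$.} Let $F=P_s^Yf$ and $\eta=P_{s'}^Y\tilde f$, where $s,s'>0$, the functions $f,\tilde f$ are Lipschitz on $Y$, and $\tilde f\ge0$. Regard $f,\tilde f$ as functions on $X$. Approximate them locally uniformly by uniformly bounded, uniformly Lipschitz functions $f_i$ and $\tilde f_i\ge0$ on $M_i$. Fix $0\le\chi\in C_c^\infty(\R^k)$ with $\int\chi=1$, and put
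\[
F_i=P_sf_i,\qquad\eta_i=\chi(b_i^1,\dots,b_i^k)\,P_{s'}\tilde f_i .
\]
Since $Y$ is compact, $\eta_i$ has compact support in $B_i$ if $R$ and $i$ are large. By \eqref{deriv}, all iterated Laplacians of $P_sf_i$ and $P_{s'}\tilde f_i$, and their gradients, are bounded uniformly in $i$. So (L3) applies to these functions, and \eqref{cacc} bounds $\int_{B_i}\Gamma_2(F_i)$. In particular $\nabla F_i\cdot\nabla b_i^a\to0$ in $L^2$. Since $\int\Delta\chi=0$,
\[
\int\eta_i\Gamma_2(F_i)=\int\Bigl(\tfrac12|\nabla F_i|^2\Delta\eta_i-\eta_i\nabla F_i\cdot\nabla\Delta F_i\Bigr)\longrightarrow\int_Y\Bigl(\tfrac12|\nabla F|^2\Delta\eta-\eta\,\nabla F\cdot\nabla\Delta F\Bigr)dm_Y .
\]

Let $\Pi_i=g-\sum_adb_i^a\otimes db_i^a$ and $\psi_i=\Delta F_i/N$. Then $|\Pi_i|^2\to N$ in $L^1$, and
\[
|\nabla^2F_i|^2\ge2\psi_i\,\nabla^2F_i\cdot\Pi_i-\psi_i^2|\Pi_i|^2 .
\]
For $b=b_i^a$, integration by parts gives
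\[
\int\eta_i\psi_i\nabla^2F_i(\nabla b,\nabla b)=-\int(\nabla F_i\cdot\nabla b)\,\nabla(\eta_i\psi_i)\cdot\nabla b-\int\eta_i\psi_i\nabla^2b(\nabla F_i,\nabla b)\to0 .
\]
Hence $\liminf\int\eta_i|\nabla^2F_i|^2\ge\frac1N\int_Y\eta(\Delta F)^2dm_Y$. Adding \eqref{weakric}, we obtain
\begin{equation}\label{BEY}
\int_Y\Bigl(\tfrac12|\nabla F|^2\Delta\eta-\eta\,\nabla F\cdot\nabla\Delta F\Bigr)dm_Y\ge\int_Y\eta\Bigl(\frac{(\Delta F)^2}N+(N-1)|\nabla F|^2\Bigr)dm_Y .
\end{equation}

Both sides are continuous in $F$ for the norm $\|(1-\Delta)^{3/2}F\|_{L^2}$, and our functions $F$ are dense for this norm. So \eqref{BEY} holds whenever $F\in D(\Delta)$ and $\Delta F\in W^{1,2}$. If $\eta\ge0$ and $\eta,\Delta\eta\in L^\infty$, apply \eqref{BEY} to $P_{s'}^Y(P_{s'}^Y\eta)$ and let $s'\to0$. Thus $Y$ satisfies the weak Bochner inequality $\mathrm{BE}(N-1,N)$. Since $Y$ is already $\RCD(0,N)$, it is $\RCD(N-1,N)$ by \cite{EKS,CM}.

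The Bonnet--Myers theorem gives $\operatorname{diam}Y\le\pi$. In the collapsed case $\dim_{\HH}Y\le N-1$ by (L1), so $\HH^N(Y)=0$. In the noncollapsed case $(Y,\HH^N)$ is $\RCD(N-1,N)$ by (L2), and the Bishop inequality \cite{DPG} gives $\HH^N(Y)\le|S^N|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A limit of $M$ along a bounded sequence is $M$ itself. If $M$ splits off a line, then it is also a limit along a divergent sequence. So only divergent sequences matter in \eqref{H} and in the definition of $\Theta_k$.

In case (ii), Theorem~\ref{C} gives \eqref{H} and $\Theta_k(M)\le|S^{n-k}|$, and Theorem~\ref{B} applies. Case (i) is the case $k=n-2$ after rescaling.

In case (iii), every unit ball in a noncollapsed limit along a divergent sequence has $\HH^n$-measure at most $\omega_n-\epsilon$, by (L1). Hence $\R^n$ is not a limit, and $(H_{n-1})$ holds. If $\R^{n-1}\times Y$ is a collapsed limit, then $\HH^1(Y)=0$. If it is noncollapsed, then $Y$ is a circle or an interval \cite{KL}, of length $L\in(0,\infty]$. The limit then contains a unit ball of measure
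\[
\omega_{n-1}\int_{|s|<\min(L/2,1)}(1-s^2)^{(n-1)/2}\,ds .
\]
So $L\le L_\epsilon$. Thus $\Theta_{n-1}(M)\le L_\epsilon$, and Theorem~\ref{B} applies.

The three model spaces satisfy the respective hypotheses. They give equality because $\VV_k(\R^k\times Y)=\operatorname{vol}Y$ for every closed manifold $Y$.
\end{proof}

\section{Examples: proof of Theorem \ref{D}}\label{s:ex}

Let $k=n-2\ge3$. Given a metric $g_0$ and a function $w$ on $\R^k$, consider the metric
\[
g=e^{2w}g_0+e^{-(k-2)w}g_{S^2}
\]
on $\R^k\times S^2$. Its volume form is $e^{2w}\,d\mathrm{vol}_{g_0}\,d\mathrm{vol}_{S^2}$. By the formulas for conformal changes and warped products, its Ricci tensor is block diagonal, with
\begin{equation}\label{ricex}
\begin{aligned}
\Ric|_{T\R^k}&=\Ric_{g_0}-(\Delta_0w)\,g_0-\tfrac{k(k-2)}2\,dw\otimes dw,\\
\Ric|_{TS^2}&=\bigl(e^{(k-2)w}+\tfrac{k-2}2e^{-2w}\Delta_0w\bigr)\,g|_{TS^2}.
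\end{aligned}
\end{equation}

\subsection*{The first metric}
Let $g_0$ be Euclidean, $r=|x|$, $E=\log(e^6+r^2)$, and $w=w_0=\epsilon E^{-1/2}$. We have $E\ge6$, $\Delta_0E\ge2/(e^6+r^2)$ and $|dE|^2\le4/(e^6+r^2)$. Hence
\[
-\Delta_0w_0\ge\frac{\epsilon E^{-3/2}}{2(e^6+r^2)},\qquad|dw_0|^2\le\frac{\epsilon^2E^{-3}}{e^6+r^2},\qquad|\Delta_0w_0|\le C\epsilon .
\]
Fix $\epsilon>0$ small. Then \eqref{ricex} gives $\Ric>0$ and
\[
\Scal=2e^{(k-2)w_0}-e^{-2w_0}\bigl(2\Delta_0w_0+\tfrac{k(k-2)}2|dw_0|^2\bigr)>2 .
\]
Since $w_0\to0$ at infinity, the metric is complete and $V(o,R)\sim4\pi\omega_kR^k$.

\subsection*{The second metric}
Let $s=\log r$, and let primes denote $d/ds$. Fix a smooth function $\gamma_0(s)$ that vanishes for $s\le0$ and equals $s^{(\sin\log\log s)/10}$ for large $s$. Put $\gamma=\epsilon_1\gamma_0$, with $0<\epsilon_1\le1$. Then $\liminf\gamma=0$ and $\limsup\gamma=\infty$ as $s\to\infty$. For large $s$,
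\[
|\gamma'|+|\gamma''|+|\gamma'''|\le C\gamma/s\le Cs^{-9/10}.
\]
Set
\[
g_0=dr^2+r^2e^{2\beta}g_{S^{k-1}},\qquad\beta=-\frac{\gamma'+(k-2)\gamma}{k-1},\qquad w=w_0+\gamma+\gamma' .
\]
For $r\le1$ this is the first metric. We have $r^2\Delta_0w=w''+(k-2)w'+(k-1)\beta'w'$. The radial and tangential eigenvalues of $r^2\Ric|_{T\R^k}$ relative to $g_0$ are
\begin{align*}
\rho_{\rm rad}&=-(k-1)(\beta''+\beta'+\beta'^2)-r^2\Delta_0w-\tfrac{k(k-2)}2w'^2,\\
\rho_{\rm tan}&=-(\beta''+\beta'+\beta'^2)+(k-2)\bigl(e^{-2\beta}-(1+\beta')^2\bigr)-r^2\Delta_0w .
\end{align*}
The terms of $\rho_{\rm rad}$ that are linear in $\gamma$ and do not involve $w_0$ cancel exactly. For large $s$ we have $-(w_0''+(k-2)w_0')\ge cs^{-3/2}$, $|w_0'|\le Cs^{-3/2}$, and $e^{-2\beta}-1\ge-2\beta\ge c\gamma$. Thus
\[
\rho_{\rm rad}\ge cs^{-3/2}-Cs^{-9/5},\qquad\rho_{\rm tan}\ge cs^{-3/2}-Cs^{-9/5}+(c-C/s)\gamma .
\]
Also $w\ge w_0\ge cs^{-1/2}$ and $|\Delta_0w|\le Ce^{-2s}$ for large $s$, so the eigenvalue of $\Ric$ on $TS^2$ exceeds $1$. All constants here are independent of $\epsilon_1$. Hence $\Ric>0$ and $\Scal>2$ for $s\ge s_0$, with $s_0$ independent of $\epsilon_1$. On the compact region $s\le s_0$ the same inequalities hold for small $\epsilon_1$, since there the metric is a small perturbation of the first one.

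Because $w'$ and $\beta'$ tend to $0$, the distance from $\{0\}\times S^2$ is $R=\int_0^re^w\,dr\sim re^w$. In particular the metric is complete. The tube of radius $R$ about $\{0\}\times S^2$ has volume
\[
4\pi k\omega_k\int_0^re^{2w+(k-1)\beta}r^{k-1}\,dr\sim4\pi\omega_kr^ke^{2w+(k-1)\beta}\sim4\pi\omega_kR^ke^{-2(k-2)\gamma}.
\]
A ball of radius $R$ about a point of $\{0\}\times S^2$ lies between the tubes of radii $R-\pi$ and $R$. So $V(o,R)/(\omega_kR^k)$ has upper limit $4\pi$ and lower limit $0$. \qed

\end{document}
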